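\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cC{\mathcal C}
\def\cU{\mathcal U}
\def\cP{\mathcal P}
\def\ev{\mathrm{even}}
\def\od{\mathrm{odd}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\title{Every Convex Polygon Moves Quasiperiodically\\ under the Pentagram Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

The diagonals joining second-nearest vertices of a convex $n$-gon $P$ cut out a smaller convex $n$-gon $T(P)$. This is the \emph{pentagram map} of Schwartz [{\bf S1}]. It acts on the space $\cC_n$ of labelled convex $n$-gons up to projective equivalence. We assume throughout that $n\ge5$.

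The map also acts on the $2n$-dimensional space $\cP_n$ of projective classes of \emph{twisted $n$-gons}. These are sequences of points $v_i\in\R\mathbb P^2$ with $v_{i+n}=\Lambda v_i$ for a projective transformation $\Lambda$, the monodromy. A twisted $n$-gon is \emph{universally convex} if it is a convex polygonal line in the open positive quadrant and $\Lambda=\mathrm{diag}(a,b)$ with $a<1<b$. Such polygons form an open $T$-invariant set $\cU_n\subset\cP_n$.

Ovsienko, Schwartz and Tabachnikov proved that the orbit of \emph{almost every} point of $\cU_n$ is quasiperiodic [{\bf OST1}], [{\bf OST2}]. The same statement for $\cC_n$ was obtained by these authors [{\bf OST3}] and by Soloviev [{\bf So}], and Weinreich [{\bf W}] treated the generic algebraic dynamics over other fields. These results discard the singular level sets of the integrals, on which an integrable system may well have separatrices. They also leave open the number of tori in a level set and the way the tori fit together. Among the special orbits, the fixed points for odd $n$ were determined by Izosimov [{\bf I}].

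We show that nothing has to be discarded: on the whole of $\cC_n$ and $\cU_n$, the pentagram map is a family of rotations. Define integers $d$ and $e$ as follows.
$$
\begin{array}{c|cc}
(d,e)& n\text{ odd}& n\text{ even}\\ \hline
\cC_n&(n-4,\,0)&(n-5,\,2)\\
\cU_n&(n-1,\,2)&(n-2,\,4)
\end{array}
$$

\begin{theorem}\label{main}
Let $X$ be $\cC_n$ or $\cU_n$. There is a real analytic diffeomorphism $\Phi=(z_1,\dots,z_d,c):X\to\C^d\times\R^e$ in which the pentagram map takes the form
$$
T(z_1,\dots,z_d,c)=(e^{i\vartheta_1}z_1,\dots,e^{i\vartheta_d}z_d,\,c^*).
$$
The real analytic functions $\vartheta_k$ depend only on $|z_1|,\dots,|z_d|$ and $c$. For odd $n$ we have $c^*=c$. For even $n$, $c^*$ is $c$ with the sign of one coordinate reversed.

The tori $\{|z_k|=\mathrm{const},\ c=\mathrm{const}\}$ are exactly the level sets of the monodromy invariants, supplemented for even $n$ by the two Casimir functions (\ref{kappa}).
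\end{theorem}

\begin{corollary}
Every point of $\cC_n$ and of $\cU_n$ lies on a real analytic torus of dimension at most $d$ on which $T$ (for odd $n$) or $T^2$ (for even $n$) is a translation. In particular, every orbit is quasiperiodic.
\end{corollary}

The method also gives an extremal property of the invariant $O_nE_n$, the product of all the corner invariants.

\begin{theorem}\label{max}
The regular $n$-gon is the only critical point of $O_nE_n$ on $\cC_n$, and it is the unique maximum.
\end{theorem}

Convexity has to be understood globally here. Local convexity is not enough, even for small perturbations.

\begin{proposition}\label{sharp}
Every neighborhood of the regular $n$-gon in $\cP_n$ contains twisted polygons whose orbits are not recurrent.
\end{proposition}

We work with the spectral curve of [{\bf So}], in the language of difference equations used in [{\bf OST2}] and [{\bf I}]. The key point is that convexity gives the monodromy an invariant cone for every positive value of the spectral parameter. This builds on Glick's operator [{\bf G}] and on its interpretation as an infinitesimal monodromy by Aboud and Izosimov [{\bf AI}]. The cone lets us locate all the branch points of the curve. After that, our model is the theory of gaps and Dirichlet eigenvalues of Jacobi matrices [{\bf vM}], in particular the global coordinates of Henrici and Kappeler for the Toda lattice [{\bf HK}]. Third order differential operators were studied in this spirit by McKean [{\bf Mc}]. The use of areas of ovals as coordinates on a space of real curves comes from Kenyon and Okounkov [{\bf KO}].

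\section{The spectral curve of a convex polygon}

\subsection{Coordinates}

Let $[t_1,t_2,t_3,t_4]=\frac{(t_1-t_2)(t_3-t_4)}{(t_1-t_3)(t_2-t_4)}$. The \emph{corner invariants} are
$$
x_i=[v_{i-2},\,v_{i-1},\,(v_{i-2}v_{i-1})\cap(v_iv_{i+1}),\,(v_{i-2}v_{i-1})\cap(v_{i+1}v_{i+2})]
$$
and $y_i$, given by the same formula with each $v_{i+j}$ replaced by $v_{i-j}$. They are coordinates on $\cP_n$, and on $X$ they lie in $(0,1)$. Put
$$
p_i=y_{i-1}x_i,\qquad q_i=x_iy_i,\qquad O_n=\prod x_i,\qquad E_n=\prod y_i,\qquad \sigma=(O_nE_n^2)^{1/3}.
$$
We label $T(P)$ as in [{\bf OST1}], so that its corner invariants are
\begin{equation}\label{T}
x_i'=x_i\,\frac{1-q_{i-1}}{1-q_{i+1}},\qquad y_i'=y_{i+1}\,\frac{1-q_{i+2}}{1-q_i}.
\end{equation}
Note that $p_i'=q_i$. For even $n$ set
\begin{equation}\label{kappa}
\kappa_x=\log\frac{\prod_{\ev}x_i}{\prod_{\od}x_i},\qquad
\kappa_y=\log\frac{\prod_{\ev}y_i}{\prod_{\od}y_i},\qquad \kappa=(\kappa_x,\kappa_y).
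\end{equation}
By (\ref{T}), the map $T$ preserves $\kappa_x$ and reverses $\kappa_y$. For odd $n$, all conditions on $\kappa$ below are void.

Lift the vertices of $P\in X$ to vectors $U_i\in\R^3$ generating a pointed convex cone, and let $K$ be the closure of this cone. Four consecutive vectors satisfy a linear relation with alternating signs. After a positive rescaling of the $U_i$ it reads
\begin{equation}\label{U}
U_{i+2}=U_{i+1}-y_i(U_i-p_iU_{i-1}),
\end{equation}
the coefficients being identified by computing the two cross ratios. Then $U_{i+n}=\Lambda U_i$ for a linear map $\Lambda$ with $\Lambda K=K$. On $\cC_n$ this map is a positive scalar. On $\cU_n$ it has three distinct positive eigenvalues, and we let $\ell_1,\ell_2>0$ be the logarithms of their consecutive ratios.

The vector $c$ of Theorem \ref{main} consists of $\kappa_x,\kappa_y$ if $n$ is even, and of $\log\ell_1,\log\ell_2$ if $X=\cU_n$. Note that $\dim X=2d+e$.

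\begin{lemma}\label{compact}
A sequence in $X$ along which $O_nE_n$ is bounded away from $0$ and $c$ is bounded has a subsequence converging in $X$.
\end{lemma}

\begin{proof}
We may assume that the corner invariants have positive limits and that $U_0,U_1,U_2$ is the standard basis, so that all $U_i$ converge. In the limit, consecutive triples are independent and $\det(U_i,U_{i+1},U_j)\ge0$ for all $i,j$. Thus each side lies on a supporting line of the convex hull, and each vertex lies on two such lines. So the limit polygon runs from corner to corner along the boundary of its convex hull. Either its vertices are distinct, or it runs periodically around a convex polygon, which has at least four vertices by (\ref{U}).

For $\cC_n$, the total turning in $n$ steps remains $2\pi$, so the limit is a convex $n$-gon. For $\cU_n$, the limit of $\Lambda$ has distinct positive eigenvalues. No power of it fixes four points in general position, so the vertices are distinct. Its three eigencovectors can be chosen nonnegative on the $U_j$, since this is so along the sequence. They are in fact positive, since a line cannot contain the infinitely many corners $v_{j+kn}$. Using them as homogeneous coordinates, we see that the limit is universally convex.
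\end{proof}

\subsection{The Monodromy Invariants}

Rescaling $(x_i,y_i)\mapsto(x_i/t,ty_i)$ turns (\ref{U}) into the scalar equation
\begin{equation}\label{eq}
\psi_{i+2}=\psi_{i+1}-ty_i(\psi_i-p_i\psi_{i-1}).
\end{equation}
Put $\Psi_i=(\psi_{i-1},\psi_i,\psi_{i+1})^{\top}$. Let $M(t)$ be the shift by $n$ on solutions, that is, the matrix taking $\Psi_0$ to $\Psi_n$. One step of (\ref{eq}) has determinant $ty_ip_i$, so $\det M=\sigma^3t^n$.

The trace of $M$ is a sum over the tilings of $\Z/n$ by tiles of lengths $1,2,3$, with weights $1$, $-ty_i$, $ty_{i-1}x_iy_i$. Running (\ref{eq}) backwards gives the same description of $O_nE_n\tr M^{-1}$, with weights $1$, $-x_i/t$, $x_iy_ix_{i+1}/t$. Hence
\begin{equation}\label{R}
R(t,w):=\det(w-M(t))=w^3-w^2\sum_{k=0}^{[n/2]}E_kt^k+wE_nt^n\sum_{k=0}^{[n/2]}O_kt^{-k}-\sigma^3t^n,
\end{equation}
where $O_0=E_0=1$. The $O_k,E_k$, together with $O_n,E_n$, are the \emph{monodromy invariants} of [{\bf S2}]. Formula (\ref{R}) shows that one root $w$ tends to $1$ as $t\to0$ and one root tends to $O_nE_n$ as $t\to\infty$. In both limits the other two roots have exact order $|t|^{n/2}$.

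If $\psi$ solves (\ref{eq}), put $\psi_i'=\psi_{i+2}+ty_i\psi_i=\psi_{i+1}+ty_{i-1}q_i\psi_{i-1}$. Then
\begin{equation}\label{lax}
\psi_i'-q_i\psi_{i-1}'=(1-q_i)\psi_{i+1},\qquad \psi_{i-1}'-\psi_i'=ty_{i-1}(1-q_i)\psi_{i-1}.
\end{equation}
It follows that $\psi\mapsto\psi'$ is an isomorphism onto the solutions of (\ref{eq}) for $T(P)$. So $T$ preserves $R$.

On $\cC_n$ we have $M(1)=\sigma I$. To treat both spaces together, put $\hat w=w/\sigma$ and
$$
N=\frac M\sigma,\quad \nu=\hat w\quad\text{on }\cU_n;\qquad\quad
N=\frac{M/\sigma-I}{t-1},\quad \nu=\frac{\hat w-1}{t-1}\quad\text{on }\cC_n.
$$
In both cases $N$ is polynomial in $t$. Let $S(t,\nu)=\det(\nu-N(t))$. Finally, put $m=[(n-1)/2]$. Then $d=2m$ on $\cU_n$ and $d=2m-3$ on $\cC_n$.

\subsection{Positivity}

We use the Perron--Frobenius theorem for cones [{\bf V}]. It says that if a linear map sends $K\setminus\{0\}$ into the interior of $K$, then it has a simple positive eigenvalue that exceeds the moduli of the others, with an eigencovector positive on $K\setminus\{0\}$.

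\begin{lemma}\label{perron}
(a) For $t<0$ the eigenvalues of $M(t)$ are real and have distinct moduli.

(b) For $t>0$, $t\ne1$, the matrix $M(t)$ has a simple positive eigenvalue, the \emph{Perron root}, whose eigenvector is a positive solution $\chi$ of (\ref{eq}). In modulus it is strictly the largest eigenvalue if $t<1$, and strictly the smallest if $t>1$.

(c) On $\cC_n$, the corresponding eigenvalue of $N(t)$ continues through $t=1$ as a simple eigenvalue, and $\chi$ remains positive.
\end{lemma}

\begin{proof}
(a) Recall that $0<p_i<1$. In the variables $(\psi_{i-1},\,\psi_i-\psi_{i-1},\,\psi_{i+1}-\psi_i)$, one step forward is a matrix with sign pattern
$\left(\begin{smallmatrix}+&+&0\\0&0&+\\+&+&0\end{smallmatrix}\right)$.
In the variables $(\psi_{i+1},\,p_{i+1}\psi_i-\psi_{i+1},\,p_i\psi_{i-1}-\psi_i)$, one step backward has the same pattern. A product of three or more such matrices is positive. So both $M$ and $M^{-1}$ have a simple dominant eigenvalue.

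(b) Let $\pi_i$ be the projection onto $\mathrm{span}(U_i,U_{i+1})$ along $U_{i+2}-U_{i+1}$, and write $\pi_iv=a_i(v)U_i+b_i(v)U_{i+1}$. By (\ref{U}), the covector $a_i$ vanishes on the side $v_{i+1}v_{i+2}$, and $b_i$ vanishes on the side $v_{i-1}v_i$. By convexity each is positive on the rest of $K$. Thus $\pi_iK\subset K$.

Put $G=\pi_0+\dots+\pi_{n-1}$. The sides $v_{j+1}v_{j+2}$ and $v_{j-2}v_{j-1}$ are disjoint, so $a_j+b_{j-1}>0$ on $K\setminus\{0\}$. Taking $j=1,2,3$, we see that $G$ maps $K\setminus\{0\}$ into the interior of $K$.

Encode a solution of (\ref{eq}) by the covectors $l_i$ with $l_i(U_j)=\psi_j$ for $|j-i|\le1$. Comparing (\ref{U}) with (\ref{eq}) gives
$$
l_{i+1}=l_i\circ H_i(t),\qquad H_i(t)=tI+(1-t)\pi_i.
$$
Therefore $M(t)$ is conjugate to the transpose of $H_0(t)\cdots H_{n-1}(t)\Lambda$.

For $0<t<1$ each $H_i(t)$ preserves $K$, and their product is $t^{n-1}(1-t)G$ plus a map preserving $K$. So the Perron--Frobenius theorem applies. Starting from the positive eigencovector $l_0$, all the $l_i$ are positive on $K\setminus\{0\}$, and so $\chi_i=l_i(U_i)>0$. For $t>1$, apply the same argument to $M^{-1}$, using $H_i(t)^{-1}=H_i(1/t)$.

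(c) Differentiating the product at $t=1$ shows that $N(1)$ is the transpose of $nI-G$. So the eigenvalue of $N(1)$ with least real part is simple and has a positive eigencovector. Since $\hat w=1+(t-1)\nu$, its continuation gives the largest $|w|$ for $t$ slightly below $1$, and the smallest $|w|$ for $t$ slightly above $1$.
\end{proof}

\subsection{The Gaps}

Let $\Delta(t)$ be $t^{-n}$ times the discriminant of $S$ in $\nu$. By the orders of the roots at $0$ and $\infty$, it is a polynomial of degree at most $2n$ on $\cU_n$ and at most $2n-6$ on $\cC_n$. We regard it as a form of exactly this degree, so that a drop in degree counts as a zero at $\infty$.

For odd $n$, the form $\Delta$ does not vanish at $0$ or $\infty$. For even $n$, it is nonnegative at both points, by Lemma \ref{perron}(a). For $t>0$, it is negative exactly when the two non-Perron roots are not real. This happens exactly when the quadratic form
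$$
Q_t(u)=\det(u,N(t)u)
$$
on the plane of real solutions modulo $\chi$ is definite.

\begin{proposition}\label{gaps}
The following is a complete list of the zeros of $\Delta$.
\begin{enumerate}
\item The endpoints of $d$ disjoint intervals $G_1<\dots<G_d$ in $(0,\infty)$, the \emph{gaps}. A gap is either \emph{open}, with two simple zeros as endpoints, or \emph{collapsed} to one double zero. The form $Q_t$ has opposite signs on the two sides of each gap. At a collapsed gap, $N$ is diagonalizable.
\item On $\cU_n$, two simple zeros bounding a \emph{central interval} around $t=1$. On $\cC_n$, two simple non-real zeros.
\item For even $n$, two simple zeros $e_0\ge0$ and $e_\infty\le\infty$, bounding the \emph{end intervals} $[0,e_0]$ and $[e_\infty,\infty]$.
\end{enumerate}
All these intervals are disjoint, and $\Delta<0$ on the rest of the positive axis.
\end{proposition}

\begin{proof}
For a solution $\psi$ put $u_i=\psi_{i+1}/\chi_{i+1}-\psi_i/\chi_i$. Then $(u_0,u_1)$ are coordinates on the solutions modulo $\chi$, and
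\begin{equation}\label{red}
u_{i+1}=\frac{\chi_{i+1}-\chi_{i+2}}{\chi_{i+2}}\,u_i-\frac{ty_ip_i\chi_{i-1}}{\chi_{i+2}}\,u_{i-1}.
\end{equation}
The coefficients are periodic and the last fraction is positive. So a fundamental solution $u_i\in\R^2$ always turns in the same direction. Let $\rho(t)$ be the average angle through which it turns per period. This is the rotation number of the monodromy of (\ref{red}), and it is continuous in the coefficients. If $\rho\notin\pi\Z$, the monodromy is conjugate to a positive multiple of the rotation by $\rho$. In that case $Q_t$ is definite. Up to a fixed sign, it has the sign of $\sin\rho$ on $\cU_n$ and the sign of $(t-1)\sin\rho$ on $\cC_n$.

As $t\to1$, the $u_i$ become the edge vectors of $P$ in the affine chart $\chi=1$. So $\rho\to j_0\pi$, where $j_0=2$ on $\cC_n$ and $j_0=0$ on $\cU_n$.

As $t\to0$ we have $\chi_{i+1}/\chi_i=1+O(t)$, and as $t\to\infty$ we have $\chi_{i+1}/\chi_i\to p_{i+1}$. In both limits, the substitution $u_i\mapsto t^{i/2}u_i$ makes (\ref{red}) converge to an equation $u_{i+1}=-b_iu_{i-1}$ with $b_i>0$. Its solutions turn by $\pi$ in two steps. Hence $\rho\to n\pi/2$.

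We can therefore choose points
$$
s_m'<\dots<s_{j_0}'<1<s_{j_0}<\dots<s_m,\qquad \rho(s_j)=\rho(s_j')=(j+\tfrac14)\pi.
$$
At each of them $\Delta<0$. The sign of $Q_t$ changes between any two consecutive points, except between $s_0'$ and $s_0$ on $\cU_n$. This gives $d$ intervals, in each of which $Q_t$ fails to be definite somewhere. Each of them contains at least two zeros of $\Delta$, counted with multiplicity. For even $n$, each of $[0,s_m')$ and $(s_m,\infty]$ contains a further zero. We have now found $2n-2$ zeros on $\cU_n$ and $2n-8$ zeros on $\cC_n$, so exactly two remain.

On $\cU_n$ we have $\Delta(1)>0$, so these two lie in $(s_0',1)$ and $(1,s_0)$. On $\cC_n$, suppose that all zeros were real. Then the roots of $S$ would be holomorphic in the upper half-plane. By Lemma \ref{perron}(b,c), one of them would have the Perron root as its boundary value along the whole positive axis. It would give the largest eigenvalue of $M$ near $t=0$ and the smallest near $t=\infty$. Following it along the negative axis contradicts Lemma \ref{perron}(a). So the two remaining zeros are non-real and conjugate.

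Thus all the lower bounds above are equalities, which gives the list. At a collapsed gap, $Q_t$ is a limit of both positive and negative definite forms. So it vanishes, and $N$ is scalar modulo $\chi$.
\end{proof}

\subsection{The Ovals}

The polynomial $R$ is irreducible. Otherwise it would have a real root polynomial in $t$, necessarily a monomial since it divides $t^n$. This root would be the Perron root at $s_m'$ and $s_m$, hence on all of $(0,1)$ and $(1,\infty)$. But a monomial cannot tend to $1$ at $0$ and to $O_nE_n<1$ at $\infty$.

Let $\Gamma$ be the compact Riemann surface of $R=0$, with its real structure. Let $g$ be the number of open gaps. The three-sheeted cover $t:\Gamma\to\mathbb P^1$ has $2g+4$ simple branch points: the simple zeros of $\Delta$ and, for odd $n$, the points $0$ and $\infty$. So $\Gamma$ has genus $g$. Over each open gap the two non-Perron roots form a real circle, which we call an \emph{oval}.

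We call the points over $0$ and $\infty$ \emph{marked}, and write
$$
\dv t=A_*+A_0+A_1-B_*-B_0-B_1,\qquad w(A_*)=1,\quad w(B_*)=O_nE_n.
$$
They are real by Lemma \ref{perron}(a), and they lie on no oval. If $A_0\ne A_1$, these two points are joined by the real arc formed by the non-Perron roots over $[0,e_0]$. The same holds for $B_0,B_1$ over $[e_\infty,\infty]$. We call these two arcs the \emph{end arcs}. When $A_0=A_1$ or $B_0=B_1$, as always happens for odd $n$, the end arc is just this point.

Write $L(D)$ for the space of meromorphic functions $f$ with $\dv f+D\ge0$.

\begin{lemma}\label{parity}
(a) If a real divisor $D$ has degree $g-1$ and has odd degree on every oval, then $L(D)=0$.

(b) A real holomorphic $1$-form with a zero on every oval vanishes identically.

(c) Let $F=w^2/t^n$. Then $dF/F$ has no zeros off the ovals.
\end{lemma}

\begin{proof}
A real function or $1$-form has a divisor of even degree on each oval. In (a), a nonzero real $f\in L(D)$ would give an effective divisor $\dv f+D$ of degree $g-1$ meeting all $g$ ovals. In (b), the form would have $2g>2g-2$ zeros. In (c), the only zero and pole of $F$ are $B_*$ and $A_*$, so $dF/F$ has exactly $2g$ zeros. The maximum and the minimum of $F$ on each oval account for all of them.
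\end{proof}

\section{Proof of the main theorem}

\subsection{The Divisor}

A generic point of $\Gamma$ determines, up to scale, a solution of (\ref{eq}) with $\psi_{i+n}=w\psi_i$. The ratios $r_i=\psi_{i+1}/\psi_i$ are meromorphic functions on $\Gamma$, and
\begin{equation}\label{ric}
r_{i-1}r_i(r_{i+1}-1)=-ty_i(r_{i-1}-p_i),\qquad r_i(A_*)=1,\qquad r_i(B_*)=p_{i+1}.
\end{equation}
Let $Y_i(t)$ be the matrix that takes $\Psi_i$ to $(\psi_i,(N\psi)_i,(N^2\psi)_i)^\top$, for any solution $\psi$. On an eigenvector,
\begin{equation}\label{Y}
Y_i\Psi_i=\psi_i\,(1,\nu,\nu^2)^\top.
\end{equation}

\begin{lemma}\label{dirichlet}
The zeros of $\det Y_0$ in $\C^*$ are simple, and they consist of one point $t_k$ in each gap $G_k$. At $t_k$ there is an eigenvector of $N$ with $\psi_0=0$ and with a non-Perron eigenvalue $\nu_k$.
\end{lemma}

\begin{proof}
Write $\psi_j=\alpha_j\psi_1+\omega_j\psi_0+\beta_j\psi_{-1}$. In (\ref{eq}), a factor $t^{\pm1}$ arises only with a step of length $2$ or $3$. So the exponents of $t$ lie in the following ranges, where $m'=[n/2]\le m+1$:
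$$
\begin{array}{lll}
\alpha_n:[0,m],&\beta_n:[1,m'],&\omega_n:[0,m'],\\
\beta_{-n}:[-m,0],&\alpha_{-n}:[-m',-1],&\omega_{-n}:[-m',0].
\end{array}
$$
Thus $Z=\alpha_n\beta_{-n}-\beta_n\alpha_{-n}$ has exponents in $[-m,m]$. Up to a nonzero constant, $\det Y_0$ equals $t^nZ$ on $\cU_n$ and $t^nZ/(t-1)^3$ on $\cC_n$. It is not identically zero. Otherwise, by (\ref{Y}), $\psi_0$ would vanish on one sheet of $\Gamma$, hence on all three by irreducibility. So $\det Y_0$ has at most $d$ zeros in $\C^*$.

For $t$ near $G_k$, consider the real $N$-invariant plane complementary to $\chi$. If $\psi_0$ vanishes on this whole plane for some $t\in G_k$, the plane contains the required eigenvector. Otherwise the condition $\psi_0=0$ defines a line in it that varies continuously with $t$. On this line $Q_t$ changes sign across the gap, so it is an eigenline for some $t\in G_k$. By (\ref{Y}) we get a zero of $\det Y_0$ in every gap, and there is no room for more.
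\end{proof}

The count also shows that $Z$ has exact order $t^{-m}$ at $0$ and $t^m$ at $\infty$.

Put $S_k(\nu)=S(t_k,\nu)/(\nu-\nu_k)$. If $G_k$ is collapsed, then $S_k(N(t_k))=0$. If $G_k$ is open, the eigenspace of $\nu_k$ is a line, since a plane would force a multiple zero of $\Delta$. This line contains the image of $S_k(N(t_k))$, and $\psi_0$ vanishes on it. In both cases the coefficient vector of $S_k$ lies in the left kernel of $Y_0(t_k)$, which is one-dimensional. This has two consequences. First, $t_k$ and $\nu_k$ are analytic functions on $X$. Second, by (\ref{Y}) and Cramer's rule,
\begin{equation}\label{V}
\frac{\Psi_0}{\psi_0}=\frac{V(t,\nu)}{\det Y_0(t)},\qquad V(t_k,\nu)=C_kS_k(\nu).
\end{equation}
Here $V$ is polynomial in $(t,\nu)$, the $C_k$ are constant vectors, and both depend analytically on $P$.

Consider the function $S_k(\nu)/(t-t_k)$ on $\Gamma$, near the fiber over $t_k$. If $G_k$ is collapsed, it is regular, because the fiber is unramified and $S_k$ vanishes on it. If $G_k$ is open, it equals a regular function divided by $\nu-\nu_k$. So its only possible pole is at $(t_k,\nu_k)$, and this pole is simple since $t-t_k$ or $\nu-\nu_k$ is a local coordinate there.

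Let $D_0$ be the sum of the points $(t_k,\nu_k)$ over the open gaps. It has one point on each oval. Away from the marked points, scale $\Psi_0$ locally to be holomorphic and nonzero. Then, by what we have just shown, $D_0$ is the divisor of zeros of $\psi_0$. Shifting the labels, we get in the same way the divisor $D_i$ of zeros of $\psi_i$.

\begin{lemma}\label{divisor}
The marked points can be labelled, with indices modulo $2$, so that
$$
\dv r_i=D_{i+1}-D_i+A_i-B_i.
$$
For even $n$,
\begin{equation}\label{F}
\begin{array}{ll}
F(A_0)=(E_n\prod_{\od}x_i)^2,\qquad&F(B_0)=(\prod_{\od}y_i)^2,\\[3pt]
F(A_1)=(E_n\prod_{\ev}x_i)^2,&F(B_1)=(\prod_{\ev}y_i)^2.
\end{array}
\end{equation}
\end{lemma}

\begin{proof}
Only the marked points remain to be examined. Solving the equations $\psi_{\pm n}=w^{\pm1}\psi_0$ gives
$$
r_0=\frac{\beta_{-n}(w-\omega_n)-\beta_n(w^{-1}-\omega_{-n})}{Z},\qquad
\frac1{r_{-1}}=\frac{\alpha_n(w^{-1}-\omega_{-n})-\alpha_{-n}(w-\omega_n)}{Z}.
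$$
By the ranges of exponents, the first expression is bounded as $t\to0$ and the second is bounded as $t\to\infty$. So no $r_i$ has a pole over $0$ or a zero over $\infty$.

Apply (\ref{Y}) to the three eigenvectors over a generic $t$ and take determinants. We find that the product of $r_i$ over the three sheets is $ty_ip_i\det Y_{i+1}/\det Y_i$. This has a simple zero at $0$ and a simple pole at $\infty$. So $r_i$ has exactly one zero over $0$ and one pole over $\infty$, both simple. By (\ref{ric}) they are not $A_*$ or $B_*$. Comparing orders in (\ref{ric}) shows that two consecutive functions $r_i$ cannot share this zero, or this pole, at an unramified point. So the zeros and poles alternate as claimed.

Finally let $n$ be even and $i$ odd. Then (\ref{ric}) gives $r_{i-1}r_i\sim-ty_ip_i$ at $A_0$, and $r_ir_{i+1}\sim-ty_i$ at $B_0$. Since $w=r_0\cdots r_{n-1}$, this gives the first line of (\ref{F}). The second line follows by shifting the labels.
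\end{proof}

\subsection{The Map $\Phi$}

Let $\tau_k$ be the midpoint of $G_k$ and $\gamma_k$ its half-length. Near $G_k$, the non-Perron roots $\nu_\pm$ satisfy
$$
\tfrac14(\nu_+-\nu_-)^2=\bigl(\gamma_k^2-(t-\tau_k)^2\bigr)\,u(t)^2,\qquad u>0.
$$
By Weierstrass preparation, $\tau_k$, $\gamma_k^2$ and $u$ depend analytically on the coefficients of $S$. Put
$$
\xi=\frac{\nu-\frac12(\nu_++\nu_-)}{u(t)},\qquad \zeta=t-\tau_k+i\xi.
$$
The oval is then the circle $\zeta=\gamma_ke^{i\varphi}$, which shrinks to a point when the gap collapses. Let $\zeta_k$ be the value of $\zeta$ at $(t_k,\nu_k)$. It is an analytic function on $X$, and $|\zeta_k|=\gamma_k$.

We measure the size of the gap by
\begin{equation}\label{I}
I_k=\int_{G_k}\left|\frac{\log(w_+/w_-)}{t-1}\right|dt=\left|\oint\log|\hat w|\,\frac{dt}{t-1}\right|,
\end{equation}
where $w_\pm$ are the non-Perron eigenvalues of $M$ and the second integral is over the oval. The first integrand is $|\xi|$ times a positive analytic function of $t$ and $S$. This holds also at $t=1$ on $\cC_n$, where $\hat w_\pm=1+(t-1)\nu_\pm$. Substituting $t=\tau_k+\gamma_k\cos\varphi$, we get $I_k=\gamma_k^2J_k$, where $J_k$ is a positive analytic function of $S$.

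For the angles we use the real $1$-forms
$$
\Omega=\frac{a(t)\hat w+b(t)}{t\,R_w}\,dt,\qquad a\in\mathrm{span}(t,\dots,t^m),\quad b\in\mathrm{span}(t^{n-m},\dots,t^{n-1}).
$$
On $\cC_n$ we require in addition that $a(1)=0$ and that $a+b$ vanish doubly at $1$. In both cases the pairs $(a,b)$ form a fixed vector space of dimension at least $d$, and $\Omega=(\tilde a\nu+\tilde b)\,dt/(tS_\nu)$ for some polynomials $\tilde a(t),\tilde b(t)$.

These forms are holomorphic at the marked points. Indeed, $R_w$ has order $1$ at $A_*$, order $t^{n/2}$ at $A_i$, and order $t^n$ over $\infty$. The only exception is an extra factor $t^{1/2}$ at $A_i$, or $t^{-1/2}$ at $B_i$, when $n$ is even and that point is ramified. The numerator is $O(t)$ at $A_*$, $O(t^{n-m})$ at $A_i$, $O(t^{n-1})$ at $B_*$ and $O(t^{m+n/2})$ at $B_i$. Hence $\Omega$ is holomorphic on $\Gamma$, except for possible simple poles over the collapsed gaps.

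Near $G_j$ we can write $\Omega=-f\,dt/\xi$, where $f$ is real analytic in $\zeta$ and $S$. On the oval this reads $\Omega=f\,d\varphi$. Define two analytic functions on $X$ by
$$
\langle\Omega\rangle_j=\frac1{2\pi}\int_0^{2\pi}f(e^{is}\zeta_j)\,ds,\qquad
\Theta_j(\Omega)=\frac1{2\pi}\int_0^{2\pi}(s-\pi)f(e^{is}\zeta_j)\,ds.
$$
The first depends only on $S$. It is the period over the oval divided by $2\pi$ if $G_j$ is open, and a nonzero multiple of the residue if $G_j$ is collapsed. The second, as $\zeta_j$ moves around the oval, is a primitive of $\Omega-\langle\Omega\rangle_j\,d\varphi$.

If all $\langle\Omega\rangle_j$ vanish, then $\Omega$ is holomorphic and has a zero on every oval. So $\Omega=0$ by Lemma \ref{parity}(b), and $a=b=0$. Therefore there are unique forms $\Omega_1,\dots,\Omega_d$, analytic in $S$, with $\langle\Omega_k\rangle_j=\delta_{jk}$. Those that correspond to open gaps are a basis of the holomorphic forms on $\Gamma$. We define
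\begin{equation}\label{z}
z_k=\sqrt{J_k}\;\zeta_k\exp\Bigl(i\sum_{j=1}^d\Theta_j(\Omega_k)\Bigr),\qquad \Phi=(z_1,\dots,z_d,c).
\end{equation}
The map $\Phi$ is real analytic on all of $X$, and $|z_k|^2=I_k$. For fixed $S$, the angles $\arg z_k$ of the open gaps are, up to constants, the Abel map of the divisor $D_0$.

\subsection{The Differential of $\Phi$}

Let $\delta$ be a tangent vector to $X$ at $P$. On $\cU_n$ we assume that $\delta\ell_1=\delta\ell_2=0$. Differentiating at fixed $t$, we get a real meromorphic function and a real meromorphic form on $\Gamma$:
$$
h=\delta\log\hat w,\qquad \eta=\frac{h\,dt}{t-1}.
$$
If $h=0$, then the characteristic polynomial of $M/\sigma$ has zero variation, by irreducibility. In that case $\delta R=0$ as well, since $1/\sigma$ is the constant term of $\tr M/\sigma$.

\begin{lemma}\label{eta}
The function $h$ is finite at the marked points. The form $\eta$ is a holomorphic section of the canonical bundle twisted by $B_*+B_0+B_1$, a bundle of degree $2g+1$. Moreover:
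\begin{enumerate}
\item if $G_k$ is open and $\delta I_k=0$, then $\eta$ has at least two zeros on its oval;
\item if $n$ is odd or $\delta\kappa_x=0$, then $\eta$ has a zero on the end arc at $0$;
\item if $n$ is odd or $\delta\kappa_y=0$, then $\eta$ has a zero on the end arc at $\infty$.
\end{enumerate}
In particular, if $\delta c=0$ and $\delta I_k=0$ for all $k$, then $\delta R=0$.
\end{lemma}

\begin{proof}
The form $\delta\nu\,dt=-\delta S\,dt/S_\nu$ is holomorphic at the smooth points of $S=0$ with $t\in\C^*$. At a collapsed gap we have $\delta(\gamma_k^2)=\delta|\zeta_k|^2=0$. Then $\xi\,\delta\xi=(t-\tau_k)\,\delta\tau_k$, so $\delta\nu$ is bounded there too. On $\cC_n$ we have $\eta=\delta\nu\,dt/\hat w$. On $\cU_n$ the function $h$ vanishes over $t=1$, because $\delta\ell_1=\delta\ell_2=0$. Hence $\eta$ is holomorphic over $\C^*$.

Near a marked point, $\hat w$ is a fixed power of $t$ times a nonvanishing analytic function of $P$ and of $t^{\pm1}$ (or $t^{\pm1/2}$, for odd $n$). This makes $h$ finite there. The one exception is a ramified point with $n$ even, say $B_0=B_1$. There $w=t^{n/2}(a\pm\sqrt b)$, with $a,b$ analytic in $(1/t,P)$ and $a\ne0$, and $b$ has a simple zero at $t=\infty$. For all polygons, $4b(\infty)=(\prod_{\ev}y_i-\prod_{\od}y_i)^2$. So $\delta b(\infty)=0$, and $\delta\sqrt b$ is bounded. The case $A_0=A_1$ is the same. This proves the first two assertions.

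By (\ref{I}), $\delta I_k=\pm\oint\eta$, which gives item 1. For item 2, suppose first that $A_0=A_1$. Then $dt$ vanishes at this point, and so does $\eta$. Otherwise (\ref{F}) gives $h(A_1)-h(A_0)=\delta\kappa_x=0$, while $dt$ has opposite signs at the two ends of the oriented arc. So $\eta$ vanishes somewhere on the closed arc. Item 3 is the same argument for $\eta/t$, in the coordinate $1/t$.

Under the last hypothesis, $\eta$ has at least $2g+2$ zeros. So $\eta=0$.
\end{proof}

\begin{lemma}\label{inj}
If $\delta R=0$, $\delta\kappa=0$, and $\delta\zeta_k=0$ for all $k$, then $\delta=0$.
\end{lemma}

\begin{proof}
Normalize $\psi_0=1$, so that $\psi_j=r_0\cdots r_{j-1}$ for $j>0$. Each $\delta\psi_j$ is a meromorphic function on $\Gamma$. We locate its poles.

The hypotheses give $\delta t_k=\delta\nu_k=0$ and $\delta S_k=0$. So $\delta\det Y_0$ is a constant multiple of $\det Y_0$, and $\delta V(t_k,\nu)=\delta C_k\,S_k(\nu)$. By (\ref{V}) and the discussion following it, the poles of $\delta\Psi_0$ over $\C^*$ are bounded by $D_0$. By (\ref{eq}), the same holds for every $\delta\psi_j$.

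Near $A_*$ and $B_*$, the function $r_i$ is nonzero and analytic in $(t^{\pm1},P)$, and $r_i(A_*)=1$ for all $P$. Near the other marked points, $F$ is a local coordinate by Lemma \ref{parity}(c), and it remains one for nearby polygons. In this coordinate, $r_i$ is a nonvanishing holomorphic function, multiplied by $F-F(A_i)$ near $A_i$ and by $(F-F(B_i))^{-1}$ near $B_i$. The nonvanishing factor is analytic in $P$ by Cauchy's formula. The numbers $F(A_i)$ and $F(B_i)$ are analytic functions of $R$ and $\kappa$, so their variations vanish. Also, since $\delta R=0$, variation at fixed $F$ agrees with variation at fixed $t$. Thus $\delta r_i/r_i$ is regular at all marked points and vanishes at $A_*$.

Altogether,
$$
\delta\psi_j\in L\Bigl(D_0+\sum_{i=0}^{j-1}(B_i-A_i)-A_*\Bigr),
$$
and this space is zero by Lemma \ref{parity}(a). Now (\ref{eq}) gives $r_{i-1}\,\delta y_i=\delta(y_ip_i)$ for $i\ge1$. Since $r_{i-1}$ is not constant, $\delta y_i=\delta p_i=0$. So all the corner invariants have zero variation.
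\end{proof}

\begin{corollary}\label{local}
The map $\Phi$ is a local diffeomorphism.
\end{corollary}

\begin{proof}
Suppose that $\delta\Phi=0$. Then $\delta R=0$ by Lemma \ref{eta}. So $\tau_k$, $\gamma_k^2$, $J_k$ and $\Omega_k$ have zero variation. For a collapsed gap, (\ref{z}) gives $\delta\zeta_k=0$.

For the open gaps, write $\zeta_j=\gamma_je^{i\varphi_j}$. Then $0=\delta\arg z_k=\sum_j(\Omega_k/d\varphi)(\zeta_j)\,\delta\varphi_j$, where $j$ and $k$ run over the open gaps. The matrix of this system is invertible, because by Lemma \ref{parity}(b) no nonzero real holomorphic form vanishes on $D_0$. So all $\delta\zeta_j$ vanish, and $\delta=0$ by Lemma \ref{inj}. Since $\dim X=2d+e$, the corollary follows.
\end{proof}

\subsection{Properness}

\begin{lemma}\label{proper}
The map $\Phi$ is proper.
\end{lemma}

\begin{proof}
Take a sequence of polygons along which $\Phi$ is bounded. For $t>0$, $t\ne1$, put $\mu(t)=\bigl|\log|w_+/w_-|\bigr|$. This vanishes outside the intervals of Proposition \ref{gaps}.

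By Lemma \ref{parity}(c), $F$ is monotone along the end arcs. So (\ref{F}) gives $\mu\le\max(|\kappa_x|,|\kappa_y|)$ on the end intervals. Now consider the central interval. By Lemma \ref{perron}(b), the two smaller eigenvalues meet at its left end and the two larger ones meet at its right end. So the three eigenvalues form one arc, along which $F$ is monotone. For $t<1$, the points $(t,w_\pm)$ lie on this arc between the two smaller eigenvalues at $t=1$. For $t>1$, they lie between the two larger ones. Hence $\mu\le\max(\ell_1,\ell_2)$ on the central interval. Together with (\ref{I}), these estimates show that the integral of $\mu$ over any fixed compact interval in $(0,1)$ or $(1,\infty)$ is bounded along the sequence.

The Laurent polynomials $f=\tr M/\sigma$ and $f^*=\sigma\tr M^{-1}$ lie in a fixed finite-dimensional space, on which we choose a norm. Pass to a subsequence along which $f/\|f\|$ and $f^*/\|f^*\|$ converge. Choose a compact interval in $(0,1)$ on which neither limit vanishes. For each polygon, pick a point $t$ of this interval at which $\mu(t)$ is at most its mean value there.

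Let $\lambda$ be the largest eigenvalue of $M(t)/\sigma$. The product of the three eigenvalues is $t^n$. So $\lambda$ is bounded below, and the other two eigenvalues have moduli comparable to $\lambda^{-1/2}$. Therefore $\lambda\le|f(t)|+C$ and $|f^*(t)|\le C\lambda^{1/2}$, with $C$ independent of the polygon. This gives
$$
\|f^*\|\le C'(1+\|f\|)^{1/2}.
$$
The same argument for $M^{-1}$, on an interval in $(1,\infty)$, gives $\|f\|\le C'(1+\|f^*\|)^{1/2}$. So $\|f\|$ is bounded. Since $f(0)=1/\sigma$ and $O_nE_n\ge\sigma^3$, Lemma \ref{compact} applies.
\end{proof}

\subsection{The End of the Proof}

By Corollary \ref{local} and Lemma \ref{proper}, the map $\Phi$ is a covering of $\C^d\times\R^e$. To see that it has one sheet, consider a fiber with $z=0$ and $\kappa=0$. There $g=0$, $A_0=A_1$ and $B_0=B_1$. By Lemma \ref{divisor}, all the $r_i$ have the same divisor, and they all equal $1$ at $A_*$. So they coincide, and by (\ref{ric}) the corner invariants do not depend on $i$. Hence $U_{i+1}=\Lambda_0U_i$ for a linear map $\Lambda_0$.

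On $\cC_n$ this means that $P$ is projectively regular. On $\cU_n$, the map $\Lambda_0$ must be the positive diagonal $n$th root of $\Lambda$, so $P$ is determined by $\ell_1,\ell_2$. In both cases the fiber is one point, and $\Phi$ is a diffeomorphism.

The functions $|z_k|$ and $c$ are determined by $R$ and $\kappa$. Conversely, by Lemma \ref{eta}, $R$ is constant on each torus $\{|z_k|=\mathrm{const},\ c=\mathrm{const}\}$. This identifies the level sets.

It remains to compute $T$. It preserves $R$ and $\kappa_x$ and reverses $\kappa_y$, so it preserves each $|z_k|$ and takes $c$ to $c^*$. Use primes for the objects attached to $T(P)$, which has the same curve $\Gamma$. By (\ref{F}), $B_0'=B_1$. By (\ref{lax}),
$$
r_0'-q_1=(1-q_1)\,\psi_2/\psi_0'.
$$
Away from the marked points, this function has divisor $D_2-D_0'$. Among the marked points, it has a single simple pole, at $B_0'$, and it vanishes at $B_*$ because $r_0'(B_*)=p_1'=q_1$. So its divisor is $D_2-D_0'+B_*-B_1$. Combining this with the divisors of $r_0r_1$ and of $t$, we obtain the linear equivalence
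\begin{equation}\label{shift}
D_0'\sim D_0+A_*-B_1.
\end{equation}

Consider a torus on which all $z_k\ne0$. By (\ref{shift}) and Abel's theorem, the vector with entries $\arg z_k(TP)-\arg z_k(P)$ is constant on this torus modulo the period lattice. By continuity it is constant modulo $2\pi$. Such tori are dense. So, on all of $X$, the analytic function $z_k\circ T$ transforms under the rotations of $z_1,\dots,z_d$ in the same way as $z_k$.

In particular, the expansion of $z_k\circ T$ in $z_k,\bar z_k$ near $z_k=0$ contains only terms $z_k^{j+1}\bar z_k^j$. Hence $(z_k\circ T)/z_k$ is analytic everywhere, has modulus $1$, and is constant on the tori. Since $\C^d\times\R^e$ is simply connected, it equals $e^{i\vartheta_k}$ for an analytic function $\vartheta_k$, which is also constant on the tori. This proves Theorem \ref{main}. \qed

\section{The regular polygon}

\subsection{The Maximum of $O_nE_n$}

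We prove Theorem \ref{max}. By Lemma \ref{compact}, $O_nE_n$ attains its maximum on $\cC_n$. (The proof of that lemma for $\cC_n$ does not use the bound on $c$.) The regular polygon is the point $z=0$, $c=0$. So it suffices to rule out a critical point $P$ with $(z,c)\ne0$.

Let $\delta$ be the radial vector in one nonzero coordinate $z_k$, or the coordinate vector of one nonzero component of $\kappa$. Since $I_k$, $|\kappa_x|$ and $|\kappa_y|$ are determined by $R$ through smooth functions near $P$ whenever they are nonzero, we have $\delta R\neq0$, and so $\eta\ne0$. Just one of the conditions in items 1--3 of Lemma \ref{eta} fails. Hence $\eta$ has at least $2g$ zeros on the ovals and end arcs. We shall find two more, which is one too many.

Since $w(B_*)/w(A_*)=O_nE_n$ and $P$ is critical, $h$ takes the same value $a$ at $A_*$ and $B_*$. If $a=0$, these two points are zeros of $\eta$. Suppose that $a\ne0$. The Perron root gives a real arc from $A_*$ to $B_*$ over the positive axis. Along it $h/(t-1)$ is regular and changes sign, which gives one zero.

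At least one of items 2 and 3 applies. Suppose that item 3 does, so that $h(B_0)=h(B_1)$. The sum of $h$ over a fiber is zero, because $\det(M/\sigma)=t^n$. So this common value is $-a/2$. Over the negative axis, the largest eigenvalue gives a real arc from $A_*$ to $B_0$ or $B_1$. Along it $h$ changes sign, which gives the second zero. If item 2 applies instead, use the smallest eigenvalue, which joins $B_*$ to $A_0$ or $A_1$. \qed

\subsection{Twisted Polygons near the Regular One}

We prove Proposition \ref{sharp}. The regular $n$-gon is the fixed point $x_i=y_i=x$ of (\ref{T}), where $x=1/(1+2\cos2\theta)$ and $\theta=\pi/n$. Linearize (\ref{T}) in $(\log x_j,\log y_j)$, on the Fourier mode $e^{2i\theta j}$. The result is the matrix
$$
\begin{pmatrix}1+k&k\\-e^{2i\theta}k&e^{2i\theta}(1-k)\end{pmatrix},\qquad k=\frac{2ix^2\sin2\theta}{1-x^2}.
$$
Its eigenvalues are $e^{i\theta}\lambda^{\pm1}$, where
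$$
\frac{\lambda+\lambda^{-1}}2=\cos\theta\left(1+\frac{4x^2\sin^2\theta}{1-x^2}\right).
$$
The right side exceeds $1$ exactly when $x(1+2\cos\theta)>1$, and this holds because $\cos\theta>\cos2\theta$. So the differential of $T$ on $\cP_n$ has an eigenvalue inside the unit circle. By the stable manifold theorem, there are twisted polygons arbitrarily close to the regular one, and different from it, whose orbits converge to it. These orbits are not recurrent. \qed

\section*{Concluding remarks}

Theorem \ref{main} describes the motion of all convex polygons, up to knowledge of the frequencies $\vartheta_k$. The following questions are not answered here.

\begin{enumerate}
\item By (\ref{shift}), the frequencies are Abelian integrals from $B_1$ to $A_*$. On $\cC_5$ and $\cC_6$ they are rational multiples of $\pi$, since $T$ has finite order there. For $n\ge7$, is almost every orbit of $T^2$ dense in its $d$-dimensional torus?
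\item We chose the $I_k$ for convenience, and we do not claim that $\Phi$ respects the Poisson bracket of [{\bf OST2}]. Is there a natural $T$-invariant Poisson structure on $\cC_n$ whose action variables are the $I_k$, or similar integrals over the ovals?
\item For the higher-dimensional pentagram maps, is there a notion of convexity for which Lemma \ref{perron} and Theorem \ref{main} have analogues?
\end{enumerate}

\section*{References}
\begingroup
\parindent=0pt \parskip=5pt

[{\bf AI}] Q. Aboud, A. Izosimov, {\it The limit point of the pentagram map and infinitesimal monodromy}, Int. Math. Res. Not. (2022), 5383--5397.

[{\bf G}] M. Glick, {\it The limit point of the pentagram map}, Int. Math. Res. Not. (2020), 2818--2831.

[{\bf HK}] A. Henrici, T. Kappeler, {\it Global Birkhoff coordinates for the periodic Toda lattice}, Nonlinearity {\bf 21} (2008); arXiv:0802.4252.

[{\bf I}] A. Izosimov, {\it The pentagram map, Poncelet polygons, and commuting difference operators}, Compos. Math. {\bf 158} (2022); arXiv:1906.10749.

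[{\bf KO}] R. Kenyon, A. Okounkov, {\it Planar dimers and Harnack curves}, Duke Math. J. {\bf 131} (2006), 499--524.

[{\bf Mc}] H. McKean, {\it Boussinesq's equation on the circle}, Comm. Pure Appl. Math. {\bf 34} (1981), 599--691.

[{\bf vM}] P. van Moerbeke, {\it The spectrum of Jacobi matrices}, Invent. Math. {\bf 37} (1976), 45--81.

[{\bf OST1}] V. Ovsienko, R. Schwartz, S. Tabachnikov, {\it Quasiperiodic motion for the pentagram map}, Electron. Res. Announc. Math. Sci. {\bf 16} (2009), 1--8.

[{\bf OST2}] V. Ovsienko, R. Schwartz, S. Tabachnikov, {\it The pentagram map: a discrete integrable system}, Comm. Math. Phys. {\bf 299} (2010), 409--446.

[{\bf OST3}] V. Ovsienko, R. Schwartz, S. Tabachnikov, {\it Liouville--Arnold integrability of the pentagram map on closed polygons}, Duke Math. J. {\bf 162} (2013), 2149--2196.

[{\bf S1}] R. Schwartz, {\it The pentagram map}, Experiment. Math. {\bf 1} (1992), 71--81.

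[{\bf S2}] R. Schwartz, {\it Discrete monodromy, pentagrams, and the method of condensation}, J. Fixed Point Theory Appl. {\bf 3} (2008), 379--409.

[{\bf So}] F. Soloviev, {\it Integrability of the pentagram map}, Duke Math. J. {\bf 162} (2013), 2815--2853.

[{\bf V}] J. Vandergraft, {\it Spectral properties of matrices which have invariant cones}, SIAM J. Appl. Math. {\bf 16} (1968), 1208--1222.

[{\bf W}] M. Weinreich, {\it The algebraic dynamics of the pentagram map}, Ergodic Theory Dynam. Systems {\bf 43} (2023); arXiv:2104.06211.

\endgroup
\end{document}
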